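\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\ok}{\overline{k}}
\newcommand{\oV}{\overline{V}}
\newcommand{\oX}{\overline{X}}
\newcommand{\td}{\widetilde{\delta}}
\newcommand{\hd}{\widehat{\delta}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
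\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\mult}{mult}
\newcommand{\head}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\bigskip\noindent}
\newcommand{\no}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\pf}{\par\medskip\noindent{\it Proof.} }

\begin{document}
\title{Specialization of Torsors and Arithmetic Surjectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a torsor under an abelian scheme without constant part, over
a curve over a number field, has a section as soon as every closed fiber
has a point over its residue field. Over number fields this gives an
integral form of a conjecture of M.~Saito, and answers a question of
Graber, Harris, Mazur and Starr on pencils of curves of genus one. The
main tool is an injectivity theorem for the specialization of the second
cohomology of pure $l$-adic sheaves. To exclude divisible classes we give
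a proof of the Tate conjecture for surfaces over number fields.
\end{abstract}
\maketitle

\head{Introduction}%
Let $k$ be a number field, $U$ a smooth geometrically connected curve over
$k$, and $A$ an abelian scheme over $U$. Write $|U|$ for the set of closed
points, and put $G=\pi_1(U)$, $G_k=\Gal(\ok/k)$, $G_s=\Gal(\ok/k(s))$ for
$s\in|U|$. Restricting torsors to the closed fibers, we get a morphism
$$
H^1(U,A)\to\prod_{s\in|U|}H^1(G_s,A_s(\ok)).
\leqno(0.1)
$$
A torsor $X$ belongs to its kernel if and only if it is {\it arithmetically
surjective}, i.e. $X(k')\to U(k')$ is surjective for every finite extension
$k'$ of $k$. We say that $A$ has {\it no constant part} if its
$\ok(U)/\ok$-trace vanishes.

This kernel has appeared in several places. M.~Saito ([20], 0.9) conjectured
that (0.1) induces an injection on $l$-adic Tate modules when $A$ is the
variable part of the Jacobian of a Lefschetz pencil on a surface. This was
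the missing step in his reduction of the Tate conjecture for divisors to
the finiteness of Tate-Shafarevich groups. Graber, Harris, Mazur and Starr
[8] asked whether an arithmetically surjective pencil of curves of genus
one has a section. Sa\"\i di and Tamagawa [19] call the kernel of (0.1) the
Shafarevich-Tate group of $A$. They proved that its $n$-torsion is finite
for each $n$, and that the whole group is finite if $A$ is isotrivial, see
also [9]. We prove the following (see (3.3)):

\no{0.2.~Theorem.} {\it An arithmetically surjective torsor under $A$ has a
section over $\ok$. If $A$ has no constant part, it has a section over $k$,
i.e. {\rm (0.1)} is injective.}

\medskip
No finiteness of Tate-Shafarevich groups is assumed. The corresponding
kernel for tori can be nonzero, see [9], 1.3. As a consequence we have
(see (3.4)):

\no{0.3.~Corollary.} {\it {\rm (i)} Conjecture {\rm 0.9} of {\rm [20]}
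holds over number fields, and it holds before passing to Tate modules.

\smallskip\noindent
{\rm (ii)} An arithmetically surjective smooth proper family of curves of
genus one over an open subvariety of $\bP^1_k$ has a section over $k$.

\smallskip\noindent
{\rm (iii)} The kernel of {\rm (0.1)} is finite for every $A$, and
Conjecture {\rm E} of {\rm [19]} holds over number fields.}

\medskip
The Tate conjecture concerns only the divisible elements of $H^1(U,A)$, and
says nothing about a single torsor of order $l$. The obstruction to the
divisibility of such a torsor lies in $H^2(G,T_lA)$. So we need an analogue
for $H^2$ of the specialization theorems for $H^1$ in [20], 0.11 and [19].
Let $\cO$ be the ring of integers of $k$. For $U$ open in $\bA^1_k$, a
{\it model} of $U$ will mean the complement $\cU\subset\bP^1_{\cO_S}$ of
the closure of $\bP^1_k\setminus U$, where $S$ is a finite set of primes
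containing those over $l$, and this closure is \'etale over $\cO_S$. Then we
have (see (1.4)):

\no{0.4.~Theorem.} {\it Assume $k$ totally imaginary and $U\subset\bA^1_k$.
Let $T$ be a smooth torsion-free $\bZ_l$-sheaf on a model $\cU$, pure of
weight $\ne-2$. Let $\delta\in H^2(\pi_1(\cU),T)$ be a class whose image in
$H^2(G_s,T)$ is zero for every $s\in|U|$. Then its image in
$H^2(G,T/l^\nu T)$ is zero for every $\nu$. If $H^0(U_{\ok},T)=0$, its image
in $H^2(G,T)$ is zero.}

\medskip
For the proof we deform a union of horizontal and vertical curves of $\cU$
to a horizontal curve. Using Gabber's affine base change theorem and
Artin-Verdier duality, we deduce that $\delta$ vanishes on the union. We
then pass from curves to $U$ by the theorems of Chebotarev and Hilbert.
This last step follows the method of Wiesend, see [10] and [5].

By (0.4), an arithmetically surjective torsor is divisible. To conclude we
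need the following (see (3.1)):

\no{0.5.~Theorem.} {\it For a smooth projective surface $Y$ over $k$, the
space $H^2(Y_{\ok},\bQ_l(1))^{G_k}$ is spanned by divisor classes.}

\medskip
This is due to Faltings [6] for abelian varieties, and to Moonen [15] for
surfaces with $p_g=1$ and varying periods. Our argument is Diophantine. In
an infinite group of torsors there is one of large order which is very
close to the trivial torsor at a complex place, and we show that this
contradicts the product formula. The general scheme is that of
transcendence proofs such as [12], [2]. The use of Seshadri constants is
related to [13], the estimate (2.4) to Mumford's gap principle, and (2.8)
to the criteria of Gel'fond and Philippon [17].

We do not decide whether (0.1) is injective for every $A$ with a constant
part, and we do not treat base fields of positive transcendence degree.

Section 1 contains the proof of (0.4). Section 2, which is independent of
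it, gives a finiteness theorem for Brauer groups. The two are combined in
Section 3. The cohomology of profinite groups is always continuous.

\head{1. Specialization of Second Cohomology}%
We keep the assumptions of (0.4). The letter $n$ denotes a power of $l$,
and $T_n=T/nT$.

\no{1.1.} Represent $\delta$ by an extension of profinite groups
$$
1\to T\to E\to\pi_1(\cU)\to1.
$$
We write $\delta$ also for its image in
$H^2(\cU,T)=\varprojlim H^2(\cU,T_n)$. For a point $z$ of $\cU$ with values
in a finite field, the assumption on the weight gives
$$
H^0(z,T(-1))=0.
\leqno(1.1.1)
$$
For $s\in|U|$ let $Z_s$ be the normalization of the closure of $s$ in $\cU$.
By hypothesis $G_s\to\pi_1(\cU)$ lifts to $E$. A lifting maps the inertia
group of a closed point of $Z_s$ to $T$, compatibly with Frobenius, and so
kills it by (1.1.1). Hence
$$
\delta|_{Z_s}=0.
\leqno(1.1.2)
$$
For the same reason $H^1(G_s,T)=H^1(Z_s,T)$, and this $\bZ_l$-module is
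finitely generated.

By a {\it neighborhood} we mean an affine scheme $V$, \'etale over
$\bA^1_{\cO}=\Spec\cO[\tau]$, such that $V_0=\{\tau=0\}$ maps isomorphically
to $\Spec\cO$. Their limit is the henselization along $\tau=0$. If $W$ is
proper over $\bA^1_{\cO}$ with fiber $W_0$ over $\tau=0$, and $\cK$ is a
bounded below complex of torsion sheaves on $W$, then Gabber's theorem [7]
and the proper base change theorem give
$$
\varinjlim_V H^q(W_V,\cK)=H^q(W_0,\cK|_{W_0}).
\leqno(1.1.3)
$$
We need integral points of neighborhoods with a control of the degree
(compare [16]).

\no{1.2.~Lemma.} {\it For any neighborhood $V$, there is an extension $k'/k$
of degree prime to $l$ such that $V\setminus V_0$ has a point with values in
the ring of integers $\cO'$ of $k'$.}

\pf We may assume $V$ connected. Let $\oV$ be a projective closure over
$\cO$, and $\cI$ the ideal of $\oV\setminus V$. Since $V_0$ is a Cartier
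divisor on $\oV$ with trivial normal bundle, we have exact sequences
$$
0\to\cI((j-1)V_0)\to\cI(jV_0)\to\cO_{V_0}\to0.
$$
As $V_0$ is affine, the transition maps of the finite $\cO$-modules
$H^1(\oV,\cI(jV_0))$ are surjective, hence bijective for $j\gg0$. Take such
a $j$ prime to $l$. Then $\cI(jV_0)$ has a section $f$ which generates it
along $V_0$. The zero scheme of the section $f-1$ of $\cO_{\oV}(jV_0)$ is
proper over $\cO$, is contained in $V\setminus V_0$, and has generic degree
$j$. One of its horizontal components has degree prime to $l$, and we take
its normalization.

\no{1.3.~Proposition.} {\it Let $Z$ be a nonempty finite subset of $U(k)$.
After enlarging $S$, its closure $\cZ$ in $\cU$ is a disjoint union of
sections, and for every finite set $\Sigma$ of primes outside $S$ we have
$$
\delta=0\quad\text{in}\quad
H^2\bigl(\cZ\cup\textstyle\bigcup_{p\in\Sigma}U_p,\,T\bigr),
$$
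where $U_p$ is the fiber of $\cU$ over $p$.}

\pf (a) {\it The deformation.} Take binary forms $P,Q$ over $\cO$ of the same
degree such that $P$ defines $Z$, and the zeros of $Q$ are simple and lie in
$U(k)\setminus Z$. Enlarge $S$ so that $\cO_S$ is principal and $\{PQ=0\}$ is
a disjoint union of sections of $\cU$. Let $m\in\cO$ generate
$\prod_{p\in\Sigma}p$ in $\cO_S$. Let $\cN$ be the finite set of nodes
$\cZ\cap\bigcup_{p\in\Sigma}U_p$.

It is enough to prove the assertion modulo a given power $n_0$ of $l$. By
(1.1.1) there is a multiple $n$ of $n_0$ such that
$$
H^0(z,T_n(-1))\to H^0(z,T_{n_0}(-1))\quad\text{is zero for }z\in\cN.
\leqno(1.3.1)
$$
Set $M=T_n$, $M^*={\mathcal H}om(M,\mu_n)$, and
$$
W=\{mP=\tau^nQ\}\subset\bP^1_{\cO}\times\bA^1_{\cO}.
$$
Let $W^+\subset W$ be the inverse image of $\cU$. Then
$W_0^+=\cZ\cup\bigcup_{p\in\Sigma}U_p$, and we view $\cN$ as a subset of
$W^+_0$. The letter $C$ will denote an irreducible component of $W_0^+$.
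Let $i,j,e$ be the inclusions of $W\setminus\cN$, $W^+$, $W^+\setminus\cN$
in $W$. We use the same letters for their base changes. There is a pairing
$$
\cF\otimes^L\cF^*\to e_!\mu_n,\quad\text{where}\quad
\cF=Rj_*i_!M,\quad\cF^*=Ri_*j_!M^*.
$$
Since $H^2(z,M)=0$ for $z\in\cN$, the pull-back of $\delta$ to $W^+$ lifts to
a class $\td\in H^2(W^+,i_!M)=H^2(W,\cF)$.

\medskip
(b) {\it Invariants.} By class field theory we have
$$
H^3(W_0,e_!\mu_n)=\textstyle\bigoplus_CH^3_c(C\setminus\cN,\mu_n)
=\bigoplus_C\bZ/n.
$$
The invariants $\inv_C$ are normalized so that, for a closed point $c$, the
Gysin image of $\psi\in H^1(c,\bZ/n)$ has invariant $\psi({\rm Frob}_c)$.

Let $t$ be an $\cO'$-point of $V\setminus V_0$. Since $\tau(t)$ is a unit,
the fiber $W_t$ is finite and flat over $\cO'_S$ outside $S$. For
$\kappa\in H^3(W_V,e_!\mu_n)$, let $I_t(\kappa)$ be the sum of the invariants
of $\kappa$ on the normalizations of the horizontal components of $W_t$,
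counted with their multiplicities. We claim that, for $V$ small enough
depending on $\kappa$, and for all such $t$,
$$
I_t(\kappa)=[k':k]\textstyle\sum_C\inv_C(\kappa).
\leqno(1.3.2)
$$

For each $C$ we construct an effective Cartier divisor $\Gamma$ on $W_V$,
contained in $W^+_V\setminus\cN$, which maps isomorphically to the fiber of
$V$ over a prime $q$, and meets $W_0$ transversally in one point $c\in C$.
If $C=U_p$, take $q=p$ and a zero $c$ of $Q$. Along $c\times\bA^1$ the
equation of $W$ is $m=\tau^nQ/P$, and $Q/P=0$ defines $\Gamma$. If $C$ is
horizontal, take its point $c$ over some $q\notin S\cup\Sigma$. Then $W$ is
\'etale over $\bA^1_{\cO}$ at $c$, and for small $V$ we can take for $\Gamma$
the connected component of $c$ in the fiber of $W_V$ over $q$.

Let $\kappa_C$ be the Gysin image, along $\Gamma$, of the character of the
residue field $k(q)$ sending Frobenius to $1$. It has invariant $1$ on $C$
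and $0$ on the other components. Moreover
$$
I_t(\kappa_C)=\deg_{k(q)}\Gamma_t=\dim_{k(q)}\cO'/q\cO'=[k':k].
$$
By (1.1.3) we have $\kappa=\sum_C\inv_C(\kappa)\kappa_C$ on a smaller
neighborhood. This proves (1.3.2).

\medskip
(c) {\it A reciprocity law.} For $z\in\cN$, let $F_z$ and $F'_z$ be the
fraction fields of the henselizations at $z$ of the horizontal and of the
vertical component. They have uniformizers $m$ and $f=P/Q$. Let $L_z$ be the
subgroup of $H^1(F_z,M^*)\oplus H^1(F'_z,M^*)$ consisting of the pairs
$$
(b+a\cup(m),\ b-a\cup(f))\quad\text{with}\quad
a\in H^0(z,M^*(-1)),\ b\in H^1(z,M^*).
$$
Since $mf=\tau^n$, the Kummer torsors $(m)$ and $-(f)$ glue to a
$\mu_n$-torsor on the punctured henselization of $W$ at $z$. So every element
of $L_z$ is the restriction of a class on this punctured scheme. Put
$H_C=H^1_c(C,Ri_*M^*)$, so that
$$
H^1(W_0\setminus\cN,j_!M^*)=\textstyle\bigoplus_CH_C.
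$$
Let $(\chi_C)$ be an element whose local components belong to $L_z$ for all
$z$. By the Mayer-Vietoris sequence for $W_0\setminus\cN$ and the
henselizations of $W_0$ at the nodes, it lifts to $H^1(W_0,\cF^*|_{W_0})$.
By (1.1.3) it lifts further to $\chi\in H^1(W_V,\cF^*)$ for some $V$.

Apply (1.3.2) to $\kappa=\td\cup\chi$, with $t$ given by (1.2). The fiber
$W_t$ does not meet $\cN$, and $\delta$ vanishes by (1.1.2) on the part over
$\cU$ of each normalized horizontal component. Hence $I_t(\kappa)=0$. As
$[k':k]$ is prime to $l$, we get
$$
\textstyle\sum_C\inv_C(\td\cup\chi_C)=0.
\leqno(1.3.3)
$$

\medskip
(d) {\it Duality.} By Artin-Verdier duality ([14], II.3), the finite groups
$H_C$ and $H^2(C,i_!M)$ are dual. The restriction $H_C\to H^1(F,M^*)$ to the
field $F$ at a node $z$ is adjoint to
$$
\partial:H^1(F,M)=H^2_z(C,i_!M)\to H^2(C,i_!M).
$$
So (1.3.3) means that there are
$(\epsilon_z,\epsilon'_z)\in H^1(F_z,M)\oplus H^1(F'_z,M)$, orthogonal to
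$L_z$, such that
$$
\td=\textstyle\sum_z(\partial\epsilon_z+\partial\epsilon'_z)\quad\text{in}
\quad H^2(W_0^+,i_!M)=\bigoplus_CH^2(C,i_!M).
$$
Now reduce modulo $n_0$. By (1.3.1) the residues of $\epsilon_z,\epsilon'_z$
become zero, so both classes lie in $H^1(z,T_{n_0})$. They are equal, by the
orthogonality to $(a\cup(m),-a\cup(f))$ for all $a\in H^0(z,T_{n_0}^*(-1))$.
Thus $\td$ modulo $n_0$ is in the image of the first map of the exact sequence
$$
H^1(\cN,T_{n_0})\to H^2(W_0^+,i_!T_{n_0})\to H^2(W_0^+,T_{n_0}),
$$
and its image $\delta$ under the second map is zero.

\no{1.4.~Proof of (0.4).} Fix $n$. The extension $E/nT$ is the pull-back of
an extension $\overline E$ of a finite quotient $\overline G$ of $\pi_1(\cU)$
by $T_n$. We have to lift $G\to\overline G$ to $\overline E$.

Choose $s_0\in U(k)$. We denote a rational point and a corresponding section
$G_k\to G$ by the same letter. The group $\Delta=\pi_1(U_{\ok})$ is
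topologically finitely generated, so the intersection $\Delta'$ of the
kernels of all morphisms $\Delta\to\overline E$ is an open characteristic
subgroup. Since $H^1(G_{s_0},T)$ is finitely generated, the liftings
$G_k\to E$ of $s_0$ induce only finitely many morphisms $G_k\to\overline E$.
Let $G'_k$ be the intersection of their kernels. Take an open normal subgroup
$G'$ of $G$ contained in $\Delta'\cdot s_0(G'_k)$ and in the kernel of
$G\to\overline G$. By Hilbert's irreducibility theorem there is $s_1\ne s_0$
in $U(k)$ such that $s_1:G_k\to G/G'$ is surjective. We apply (1.3) to
$Z=\{s_0,s_1\}$.

The liftings of $\delta$ to the relative cohomology $H^2(\cU,\cZ;T)$ form a
compact set. We have
$$
H^2\bigl(\cZ\cup\textstyle\bigcup_{p\in\Sigma}U_p,\cZ;T\bigr)
=\bigoplus_{p\in\Sigma}H^2(U_p,\cZ_p;T).
$$
So by (1.3) any lifting can be corrected by an element of $H^1(\cZ,T)$ so
that it vanishes on $(U_p,\cZ_p)$ for $p\in\Sigma$. By compactness there is a
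lifting $\hd$ which vanishes on $(U_p,\cZ_p)$ for all $p\notin S$. Like every
lifting, it is the relative class of $E$ with respect to a pair of liftings
$\sigma_0,\sigma_1:G_k\to E$ of $s_0,s_1$.

The relative cohomology sheaves of $(\cU,\cZ;T_n)$ over $\cO_S$ are locally
constant and commute with base change, because $T_n$ is tame along the
boundary. They vanish except in degree $1$. Hence $\hd$ modulo $n$ is a class
in
$$
H^1\bigl(\cO_S,H^1(U_{\ok},Z;T_n)\bigr)
$$
which vanishes on every Frobenius element. By Chebotarev's theorem it
vanishes on the closed subgroup generated by any $g\in G_k$. This means that
the inverse image of this subgroup in $G$ has a lifting $\rho$ to
$\overline E$ such that $\rho(s_i(g))$ is conjugate to $\sigma_i(g)$ in
$\overline E$ for $i=0,1$.

Suppose $s_1(g)\in G'$. Then $s_1(g)=d\cdot s_0(g)$ with $d\in\Delta'$ and
$g\in G'_k$. So $\rho(d)=\rho(s_0(g))=1$, and $\sigma_1(g)=1$ in
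$\overline E$. Thus $\sigma_1:G_k\to\overline E$ factors through the
surjection $s_1:G_k\to G/G'$, and this gives the required lifting.

If $H^0(U_{\ok},T)=0$, the projective system $H^0(\Delta,T_n)$ is essentially
zero. As the $H^1(\Delta,T_n)$ are finite, we get
$\varprojlim^1H^1(G,T_n)=0$, and the last assertion follows.

\head{2. Brauer Groups of Arithmetic Models}%
The notation of Section 1 is no longer in force. We write $\Br$ for the
torsion of $H^2(-,{\mathbb G}_m)$. This section is devoted to the proof of

\no{2.1.~Theorem.} {\it Let $\cY$ be projective and flat over $\cO$, with
generic fiber a smooth geometrically connected surface $Y$. Then
$\Br(\cY)\to\Br(Y_{\ok})$ has finite image.}

\no{2.2.~Integral coverings.} Choose a pencil of very ample curves of genus
$g\ge1$ on $Y$. Let $C\to U$ be the family of its smooth members over an open
set $U\subset\Spec k[t]$, and $A$ its Jacobian. A class in $H^1(U,A[N])$ is
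an {\it $N$-covering}, i.e. a torsor $X$ under $A$ with a morphism
$\phi:X\to A$ such that $\phi(x+a)=\phi(x)+Na$.

For $s\in U(k)$ and a finite place $v$, fix a ring
$\Lambda=\cO_v[[(t-s)/\lambda]]$ such that $\Spec(\Lambda\otimes\bQ)$ maps to
$U$ and $C$ extends to a flat family $\cC\subset\cY\otimes\Lambda$. This is
possible for small $\lambda$, because $C_s$ extends to an $\cO_v$-point of the
Hilbert scheme. For almost all $v$ we take $\lambda=1$, and $\cC$ is smooth.
We call a covering {\it integral} if for all $s,v$ it is isomorphic over
$\Lambda\otimes\bQ$ to
$$
A\to A,\quad x\mapsto P+Nx,
\leqno(2.2.1)
$$
with $P$ the class of a line bundle of degree $0$ on $\cC$. This property is
preserved when $(N,\phi)$ is replaced by a multiple. The torsors underlying
integral coverings form a subgroup $\cB$ of $H^1(U,A)$.

Let $\beta\in\Br(\cY)$, and lift it to $c\in H^2_{\rm fl}(\cY,\mu_N)$. Its
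pull-back to each $\cC$ is zero. Indeed, a twisted line bundle exists on the
closed fiber, which is a projective curve over a finite field. It lifts to
all thickenings since coherent $H^2$ vanishes, and it is algebraizable. So
$c|_{\cC}$ is a Chern class. Let $d$ be the degree of $\cO_{\cY}(1)$ on the
curves of the pencil, and $a\in\bZ$ a lift of the degree of $c$. On $\cC$ the
class $c'=dc-a\,c_1(\cO_{\cY}(1))$ comes from a line bundle of degree
divisible by $N$, and $dc'$ from one of degree $0$. So $dc'$ defines an
integral covering by the Leray spectral sequence. Its class in
$$
H^1(\ok(t),\Pic C)=\Br(C_{\ok(t)})\supset\Br(Y_{\ok})
$$
is $d^2\beta$. Since $\Br(Y_{\ok})[d^2]$ is finite, (2.1) is reduced to the
assertion that
$$
\text{the image of $\cB$ in $H^1(U_{\ok},A)$ is finite.}
\leqno(2.2.2)
$$

\no{2.3.~Polarization.} Embed $A$ in $\bP^r\times U$ by a symmetric
rigidified line bundle $H$, and fix a basis of the Lie algebra of $A$ over
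$U$. For an $N$-covering $X$, let $\oX$ be the normalization in $X$ of the
closure of $A$ in $\bP^r\times\bP^1$, and put
$$
M=N^{-2}\phi^*H+F,\quad\text{where }F=\cO_{\bP^1}(1).
$$
This is an ample $\bQ$-line bundle on $\oX$. Each geometric fiber of $(X,M)$
is isomorphic to the corresponding fiber of $(A,H)$. At each place $v$ we
metrize $H$ and $F$, hence $M$, by the maximum of the coordinates. The basis
of the Lie algebra and $dt$ give a volume form $\eta$ on $X$.

The positive constants $c_1,c_2,\dots$ and the constants implied by
$O(\ )$ will be independent of $X$, of $N$, and of the parameters $D,R,n$
introduced below. Sums over places are weighted as in the product formula.

\no{2.4.~Lemma.} {\it There is $c_1\ge1$, depending only on $A$ and its
embedding, with the following property. If $X_{\ok}$ has no multisection of
degree $<m$, then for any points $x_1,\dots,x_m\in X(\ok)$ in distinct fibers
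and any irreducible curve $Z\subset\oX_{\ok}$ we have
$$
\textstyle\sum_i\mult_{x_i}Z\le c_1\sqrt m\,(M\cdot Z).
$$}

\noindent{\it Proof.} Put $\mu_i=\mult_{x_i}Z$. If $Z$ lies in a fiber, the
assertion follows from the very ampleness of $H$. Otherwise let
$z_1,\dots,z_d$ be the geometric generic points of $Z$ over $\ok(t)$, so that
$m\le d\le M\cdot Z$. Let $h$ be the normalized height over $\ok(t)$ defined by
$H$. It differs from the canonical height by $O(1)$. Since
$h(\phi z_a)\le N^2(M\cdot Z)/d$ and $\phi z_a-\phi z_b=N(z_a-z_b)$, we get
$$
h(z_a-z_b)\le4(M\cdot Z)/d+O(1).
$$
For $a\ne b$, Liouville's inequality bounds the sum over all places of the
orders of contact of $z_a$ and $z_b$ by $h(z_a-z_b)+O(1)$.

A branch of $Z$ at $x_i$, of multiplicity $\mu$ and of degree $e$ over the
base, gives $e$ of the $z_a$. They tend to $x_i$ with order at least
$\lambda_a=\mu/e\le1$ in the parameter of the base. So the total contact at
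$x_i$ is at least
$$
\textstyle\sum_{a\ne b}\min(\lambda_a,\lambda_b)\ge
\sum_{a\ne b}\lambda_a\lambda_b\ge\mu_i^2-\mu_i.
$$
Hence $\sum_i\mu_i(\mu_i-1)=O((M\cdot Z)^2)$. By the Cauchy-Schwarz inequality
we get $\sum_i\mu_i\le m+O(\sqrt m\,(M\cdot Z))$, and the assertion follows.

\medskip
Let $b$ be the number of geometric points of $\bP^1\setminus U$. We now fix
an integer $m$ and a rational number $\ep$ with
$$
\ep<1/(c_1\sqrt m),\qquad(m-1)\ep\ge b+2,
\leqno(2.4.1)
$$
and distinct points $s_1,\dots,s_m\in U(k)$. From now on the constants may
depend on these choices.

\no{2.5.~Lemma.} {\it There are numbers $\gamma_v\ge0$, almost all zero, with
the following property. For any integral covering $X$, each point of
$X_{s_i}(\bC_v)$ is the center of an analytic chart $\iota$ of $X$, defined on
the open unit polydisc, such that $|\iota^*\eta(0)|\ge e^{-\gamma_v}$, and
$\iota^*M^{N^2}$ has a frame $\nu$ with
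$\bigl|\log\|\nu\|\bigr|\le\gamma_vN^2$.}

\pf Over a fixed disc around $s_i$ we identify $X$ with (2.2.1), where $P=0$
if $v$ is archimedean. For almost all $v$, $A$ extends to an abelian scheme in
$\bP^r_\Lambda$, $P$ to a section of it, and $\eta$ to a volume form. We then
take the residue polydiscs, on which $M^{N^2}$ has frames of norm $1$.

Consider one of the remaining places. Since $A$ is smooth and projective over
$U$, the implicit function theorem gives charts $\iota$ of $A$ at all points of
$A_{s_i}(\bC_v)$, with a common Lipschitz constant, with $|\iota^*\eta(0)|$
bounded below, and with $t-s_i$ a fixed multiple of the first coordinate. We
may replace the metric of $H$ by the canonical one, which differs from it by a
bounded factor over the disc. If $v$ is archimedean, then $\phi^*H=H^{N^2}$
isometrically, and it is enough to shrink the charts by a fixed factor.

Assume $v$ finite. The Picard group of the closed fiber of $\cC$ is finitely
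generated, and $P$ matters only modulo $N$. So we may write
$$
P=P_0+\textstyle\sum_jn_jP_j\quad(0\le n_j<N),
$$
where the $P_j$ $(j\ge1)$ are fixed and finite in number, and $P_0$ is trivial
on the closed fiber. Then $P_0$ is obtained from the versal deformation of the
trivial bundle, whose base is a power series ring over $\Lambda$, by
substituting elements of the maximal ideal of $\Lambda$. Hence all such $P_0$
have a common Lipschitz constant on a smaller disc.

For an analytic map $f$ over $U$ from a closed polydisc to $A$, take a frame
$\nu$ of $f^*H$ and put $\ell_f=\log\|\nu\|-\log\|\nu(0)\|$. This function does
not depend on $\nu$, since units have constant absolute value. By the theorem
of the cube, $f\mapsto\ell_f$ is a quadratic form. After shrinking the polydisc
by a fixed factor, any sum $f$ of at most two of the maps $\iota,P_0,P_j$ has
image in one residue class of $\bP^r$, so that $\ell_f=O(1)$. Therefore
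$\ell_{P+N\iota}=O(N^2)$, as required.

\no{2.6.~Interpolation determinants.} Let $X$ be an integral covering such
that $X_{\ok}$ has no multisection of degree $<m$. Put
$$
J=\textstyle\prod_iX_{s_i},\qquad\Theta=\boxtimes_i\,M|_{X_{s_i}}.
$$
By (2.4) and (2.4.1), $M-\ep\sum E_i$ is ample on the blow-up of $\oX_{\ok}$
at $x_1,\dots,x_m$, for every $(x_i)\in J(\ok)$. Here the $E_i$ are the
exceptional divisors. Let $\cP$ be the vector bundle on $J$ whose fiber is the
space of jets of order $<\ep D$ of $M^D$ at these $m$ points. It has rank
$m\varrho$ with $\varrho=\binom{\ep D+g}{g+1}$. By Serre vanishing for the
family of blow-ups over $J$, the evaluation
$$
H^0(\oX,M^D)\otimes\cO_J\to\cP
$$
is surjective if $D$ is sufficiently large and divisible. Using $\eta$ we
identify $\det\cP$ with $\Theta^\Delta$, where $\Delta=D\varrho$. The power of
$\eta$ involved is at most $\Delta$.

The section ring of $M^{N^2}$ is a finite module over the subring generated by
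the monomials in the coordinates of $\bP^r\times\bP^1$. So $H^0(\oX,M^D)$ has a
$k$-basis whose sup norms are bounded independently of $D$, and are $\le1$
outside a finite set of places independent of $D$. The maximal minors of the
evaluation in this basis are sections $\theta\in H^0(J,\Theta^\Delta)$
{\it without common zeros}. By (2.5) and Cauchy's inequalities we have, for
$D$ large depending on $X$,
$$
\sup\|\theta\|_v\le e^{\gamma'_v\Delta}\quad\text{with}\quad
\gamma'_v\ge0,\quad\textstyle\sum_v\gamma'_v=O(1).
\leqno(2.6.1)
$$

\no{2.7.~Estimate at a complex place.} Fix an embedding $k\subset\bC$. Let $L$
be the local system of period lattices of $A$. Since $\pi_1(U(\bC))$ is free,
the group
$$
{\mathbb T}=H^1(U(\bC),L\otimes\bR/\bZ)
$$
is a compact torus, and is a quotient of the space of cocycles with values in
$L_{\bR}$. Every covering has a class in ${\mathbb T}$. Let $R$ be a large real
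number. We show that, if this class is close enough to $0$ and $N$ is replaced
by a suitable multiple (both depending on $R$), then there is $y\in J(\bC)$
such that for all the minors
$$
\|\theta\|\le e^{O(\Delta)}R^{-c_4\Delta}\quad
\text{on the polydisc of radius $R^{-c_3}$ around $y$.}
\leqno(2.7.1)
$$

Let $\langle\ ,\ \rangle$ be the chordal distance on $\bP^1(\bC)$, and
$\omega_0$ the Fubini-Study form of mass $1$. Put
$$
U_R=\{t:\textstyle\prod_{a\notin U}\langle t,a\rangle\ge1/R\}.
$$
We use the Fubini-Study metric on $F$ and the canonical metric on $H$. For
large $N$ this changes the metric of $M$ over the compact set $U_R$ only by a
factor $e^{O(1)}$. The curvature $\omega$ of the canonical metric is
semipositive, and has constant coefficients in the real coordinates defined
by $L$. So $q(w)=(\exp w)^*\omega$ is a semipositive quadratic form in a local
holomorphic section $w$ of the Lie algebra. Near $\bP^1\setminus U$ the periods
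and their derivatives have polynomial growth, and the imaginary part of the
period matrix is bounded below. Hence there is $c_2$ such that
$q(u)\le\omega_0/4$ on $U_R$ for every $\bC^g$-valued polynomial $u$ of degree
$<m$ with coefficients bounded by $R^{-c_2}$.

The class of $X$ is represented by a small rational cocycle $B$. After
enlarging $N$, the covering is obtained from $N:A\to A$ over the universal
cover of $U(\bC)$ by letting the fundamental group act through the translations
$\exp B$. Since $U(\bC)$ is Stein, $B$ is the coboundary of a holomorphic
section $w_B$ of the Lie algebra on the universal cover, and we can choose
$w_B$ to be $\bR$-linear in $B$. Then $\sigma=\exp w_B$ is a holomorphic section
of $X$ over $U(\bC)$. If $B$ is small, $w_B$ is bounded by $1$ near chosen
lifts of the $s_i$, and $q(w_B)\le\omega_0/4$ on $U_R$. For $u$ as above, the
curvature of $M$ along the section $\sigma_u=\sigma+\exp u$ is then
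$$
q(w_B+u)+\omega_0\le2q(w_B)+2q(u)+\omega_0\le2\omega_0\quad\text{on }U_R.
$$

Put $y=(\sigma(s_i))$ and $c_3=c_2+1$. Let $x_i=\sigma(s_i)+\exp u_i$ with
$|u_i|\le R^{-c_3}$. The maps $(t,w)\mapsto\sigma(t)+\exp(u_i+w)$ on a fixed
polydisc are charts at the $x_i$ with the properties of (2.5). Let $f$ be a
complex section of $M^D$ of sup norm $e^{O(D)}$ which vanishes to order $\ep D$
at $x_1,\dots,x_{m-1}$. If $u(s_i)=u_i$ for $i<m$, the function
$$
\log\|f(\sigma_u(t))\|-\ep D\sum_{i<m}\log\langle t,s_i\rangle
+D\sum_{a\notin U}\log\langle t,a\rangle
$$
is subharmonic on $U_R$, since its $dd^c$ is at least
$D(-2+(m-1)\ep-b)\,\omega_0\ge0$. On the boundary it is at most
$O(D)-D\log R$. So $\|f(\sigma_u(t))\|\le e^{O(D)}R^{-D}$ for $t$ near $s_m$.
By Lagrange interpolation at $s_1,\dots,s_{m-1},t$, these sections $\sigma_u$
cover the polydisc of radius $R^{-c_3}$ around $x_m$. By Cauchy's inequalities,
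the Taylor coefficients of $f$ at $x_m$ of order less than
$\min(\ep,1/(2c_3))D$ are at most $e^{O(D)}R^{-D/2}$. Their number $\varrho'$
is at least a fixed positive multiple of $\varrho$.

Up to a factor $e^{O(\Delta)}$, the value $\theta(x)$ is the determinant of a
matrix of Taylor coefficients, of size $m\varrho$ and norm $e^{O(D)}$. The
subspace killed by all the rows except these $\varrho'$ has dimension
$\ge\varrho'$, and we have just seen that the matrix has norm at most
$e^{O(D)}R^{-D/2}$ on it. So the determinant is at most
$e^{O(\Delta)}R^{-D\varrho'/2}$. This proves (2.7.1).

\no{2.8.~Product formula.} We show that (2.6.1) and (2.7.1) imply
$$
\log R=O(1).
\leqno(2.8.1)
$$
Let $n$ be a large multiple of $\Delta$. As the $\theta$ have no common zeros,
the section ring of $\Theta^\Delta$ is finite over the subring which they
generate. So $H^0(J,\Theta^n)$ has a $k$-basis $f_1,\dots,f_h$ satisfying
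(2.6.1) and (2.7.1) with $n$ in place of $\Delta$. Here $h$ is a fixed multiple
of $n^{gm}$. Consider the section $\Psi=\det(f_a(x_j))$ on $J^h$. The points of
$J(\ok)$ whose images under $\phi$ are torsion are Zariski dense, and have
$\Theta$-height $O(1)$. Evaluating $\Psi$ at $h$ such points where it is not
zero, we get from the product formula
$$
\textstyle\sum_v\log\sup\|\Psi\|_v\ge-O(nh).
\leqno(2.8.2)
$$

Let $\pi$ be the map taking a complex section of $\Theta^n$ to its jet of order
less than $\min(1,c_4/(2c_3))n$ at $y$. Over $\bC$, the pair $(J,\Theta)$ is
isomorphic to the fixed variety $\prod A_{s_i}$ with a fixed very ample bundle,
and the metrics differ by $e^{O(1)}$. Take sections $z_0,\dots,z_{gm}$ of this
bundle such that the $z_i/z_0$ are local coordinates centered at $y$. By
compactness this can be done uniformly in $y$. The monomials of degree $n$ in
the $z_i$ show that $\pi$ has a right inverse of norm $e^{O(n)}$, and that its
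rank $h'$ is at least $c_5h$. By (2.7.1) and Cauchy's inequalities we can
therefore write
$$
f_a=f'_a+f''_a,\qquad\pi f'_a=0,\qquad
\sup\|f''_a\|\le e^{O(n)}R^{-c_4n/2}.
$$
Expand $\Psi$ by multilinearity. Since the $f'_a$ lie in a space of dimension
$h-h'$, each nonzero term contains at least $h'$ of the $f''_a$. So at the
chosen place
$$
\sup\|\Psi\|\le e^{O(nh)}R^{-c_4c_5nh/2}.
$$
By (2.6.1) the other places contribute at most $O(nh)$ to (2.8.2). This gives
(2.8.1).

\no{2.9.~Proof of (2.1).} Suppose (2.2.2) is false, and fix $R$ so large that
(2.8.1) fails. The $m!$-torsion of $H^1(U_{\ok},A)$ is finite. So there are
infinitely many integral coverings whose differences are not killed by $m!$
over $\ok$. These differences have no multisection of degree $<m$. Since
${\mathbb T}$ is compact, one of them has class as close to $0$ as required in
(2.7). This contradicts (2.8).

\head{3. Torsors}%
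We first deduce (0.5) from (2.1). The comparison of $\Br(\cY)$ with
$\Br(Y_{\ok})^{G_k}$ which is needed here has been obtained in greater
generality by Qin [18]. We derive it from the argument of Bloch, Kato and
Nekov\'a\v r recorded in [20], 3.5, and from the following theorem of S.~Saito
and Sato ([21], 1.1.3, where the purity hypothesis holds by [3]): if a smooth
projective variety over a $p$-adic field has a regular projective model, then a
Brauer class vanishing at all closed points extends to this model.

\no{3.1.~Proof of (0.5).} The assertion descends along alterations and finite
extensions of $k$. So by [4], 8.2 we may assume that $Y$ is geometrically
connected and has a regular projective model $\cY$ over $\cO$. Write $H^i$ for
$H^i(Y_{\ok},\bQ_l)$, and let $c\in H^2(1)^{G_k}$. We may assume $c$ orthogonal
to the hyperplane class $\xi$.

Take $S$, containing the primes over $l$, such that $\cY$ is smooth over
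$\cO_S$. The Leray spectral sequence degenerates by the hard Lefschetz theorem,
so $c$ lifts to $\tilde c\in H^2(\cY_{\cO_S},\bQ_l(1))$. Since
$\xi:H^1(1)\to H^3(2)$ is bijective, we can normalize $\tilde c$ so that
$\tilde c\cup\xi$ has zero class in $H^1(\cO_S,H^3(2))$. Subtracting a constant
class, we may also assume that the corestriction of its value at a chosen
closed point $y_0$ is zero.

Let $v$ be a finite place, and $C$ a smooth hypersurface section of $Y_{k_v}$
containing $y_0$, with Jacobian $J$. Then $\tilde c|_C$ is determined by its
class in $H^1(k_v,V_lJ)$, and the projection and the Gysin morphism give
$$
V_lJ=\bigl(V_lJ/H^1(1)\bigr)\oplus H^3(2).
$$
The second component of the class is zero by the normalization. The first is,
up to sign, the extension obtained from
$H^2_c((Y\setminus C)_{\overline{k_v}},\bQ_l(1))$ by pull-back along $c$. If
$v\mid l$, this representation is de Rham by [11]. So the class lies in
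$H^1_g(k_v,V_lJ)$, which is the image of $J(k_v)\otimes\bQ$ by [1], 3.11. If
$v\nmid l$, then $H^1(k_v,V_lJ)=0$. In both cases $\bQ_l\tilde c$ has zero image
in $\Br(C)$.

Every closed point of $Y_{k_v}$ lies on such a curve. By the theorem of Saito
and Sato and by purity, the image of $\bQ_l\tilde c$ in $\Br(Y)$ is therefore
contained in $\Br(\cY)$. Its image in $\Br(Y_{\ok})$ is divisible, and is finite
by (2.1). So it is zero, and $c$ is algebraic by the Kummer sequence.

\no{3.2.~Corollary.} {\it For $A$ and $U$ as in Introduction, the $l$-primary
part of $H^1(U_{\ok},A)^{G_k}$ is finite.}

\pf The $l^\nu$-torsion is finite for each $\nu$, so it is enough to bound the
exponent. Shrinking $U$ only enlarges the group. Every abelian variety over
$k(U)$ is an isogeny factor of a Jacobian, so we may assume that $A$ is the
Jacobian of a smooth projective family of curves $Y'\to U$. Then
$H^1(U_{\ok},A)\to\Br(Y'_{\ok})$ has finite kernel. Let $Y$ be a smooth
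projective compactification of $Y'$, and $D$ the smooth locus of the boundary
curve. We have an exact sequence
$$
0\to\Br(Y_{\ok})\to\Br(Y'_{\ok})\to H^1(D_{\ok},\bQ/\bZ).
$$
The $l$-primary invariants of the last term are finite, because
$H^1(D_{\ok},\bQ_l)$ has weights $1$ and $2$. Those of the first term are finite
by (0.5), because the divisor classes span a direct factor of $H^2(1)$.

\no{3.3.~Proof of (0.2).} A rational section of a torsor extends, so we may
shrink $U$ and choose a finite \'etale morphism to an open subvariety of
$\bA^1_k$. Weil restriction preserves the sections, the arithmetic
surjectivity, and the absence of a constant part. So we may assume
$U\subset\bA^1_k$. The kernel of (0.1) is a torsion group, and we may assume
that the class $\alpha$ of $X$ is killed by a power $N$ of a prime $l$.

Suppose first $k$ totally imaginary, and put $T=T_lA$. It is pure of weight
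$-1$. On a suitable model, $\alpha$ comes from a class
$a\in H^1(\pi_1(\cU),T/NT)$. Let $\delta\in H^2(\pi_1(\cU),T)$ be its
coboundary. For $s\in|U|$, the restriction of $a$ to $G_s$ is the Kummer class
of a point of $A_s(k(s))$, so it lifts to $H^1(G_s,T)$. Thus (0.4) applies to
$\delta$, and $a$ lifts to $H^1(U,A[l^\nu N])$ for every $\nu$. Hence
$$
\alpha\in l^\nu H^1(U,A)[l^\infty]\quad\text{for every }\nu.
\leqno(3.3.1)
$$
By (3.2), $\alpha$ vanishes over $\ok$. If $A$ has no constant part, then
$A(U_{\ok})$ is finitely generated by the Lang-N\'eron theorem, and
$H^1(G_k,A(U_{\ok}))$ has finite exponent. By (3.2) and the exact sequence
$$
0\to H^1(G_k,A(U_{\ok}))\to H^1(U,A)\to H^1(U_{\ok},A)^{G_k},
$$
the group $H^1(U,A)[l^\infty]$ has finite exponent too. So $\alpha=0$ by
(3.3.1).

Let now $k$ be arbitrary. Arithmetic surjectivity is preserved by finite
extensions, and the first assertion follows. If $A$ has no constant part,
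$X(U_{\ok})$ is a torsor under a finitely generated group, so $G_k$ acts on it
through $\Gal(k_1/k)$ for a finite Galois extension $k_1$. Choose a totally
imaginary quadratic extension $k'$ of $k$ which is not contained in $k_1$. We
have shown that $G_{k'}$ fixes a section. Since $G_{k'}$ maps onto
$\Gal(k_1/k)$, this section is defined over $k$.

\no{3.4.~Proof of (0.3).} (i) The abelian scheme in [20], 0.9 has no constant
part, see [20], 3.4(i). So (0.2) applies, and $T_l$ is left exact.

(ii) By (0.2) we may assume that the Jacobian is constant over $\ok$, and $X$
has a section over $\ok$. Since $U$ is rational, the evaluation
$X(U_{\ok})\to X_s(\ok)$ at a point $s\in U(k)$ is then a Galois equivariant
bijection. So a $k$-point of $X_s$ gives a section over $k$.

(iii) The scheme $A$ is isogenous to the product of a constant abelian scheme
and of one without constant part. The kernel of (0.1) is finite for the first
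by [19], Theorem H, and is zero for the second by (0.2). So for $A$ it has
finite exponent, and it is finite by [19], Proposition A. This implies
Conjecture E by [19], Proposition G.

\end{document}
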